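# Meromorphic continuation of the moments of Gaussian multiplicative chaos, and its tail to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the mass of a smooth domain under subcritical Gaussian multiplicative chaos, in any dimension and for any covariance $-\log|x-y|+\text{smooth}$. We prove that $\mathbb E Z^s$ extends meromorphically to $\mathbb C$, with poles in an explicit set. We also prove that $Z$ has a smooth density and that its tail has a complete asymptotic expansion. In dimension at least two the second term is a universal, strictly negative perimeter term. For smooth domains this determines the optimal error exponent left open by Rhodes and Vargas. Further exponents come from Coulomb gases containing the dual charge $2d/\gamma$. The continuation also holds with Liouville insertions and on spheres.

## 1. Introduction

### 1.1. Setting and previous results

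Fix $d\ge1$ and $0<\gamma<\sqrt{2d}$. A *log-kernel* on an open set $D\subset\mathbb R^d$ is a positive semidefinite kernel
$$K(x,y)=-\log|x-y|+f(x,y),\qquad f\in C^\infty(D\times D).$$
Let $X$ be the centred Gaussian field with covariance $K$, and let $M=M_K=e^{\gamma X-\frac{\gamma^2}2\mathbb EX^2}dx$ be its multiplicative chaos. Let $A$ be a nonempty bounded open set with $C^\infty$ boundary and $\bar A\subset D$, and let $g>0$ be smooth on $D$. Put
$$Z=\int_Ag\,dM,\qquad \kappa_0=\frac{2d}{\gamma^2},\qquad g_s(x)=g(x)^s\,e^{\frac{\gamma^2}2s(s-1)f(x,x)}.$$
The moment $\mathbb EZ^s$ is finite exactly for $s<\kappa_0$.

Barral and Jin [BJ] found the leading tail term for the exact kernel on an interval. For $d=2$, $f=0$ and $g=1$, Rhodes and Vargas [RV] obtained the leading term with an error $o(t^{-\kappa_0-\delta})$. They noted that the optimal $\delta$ is unknown. Wong [W] proved in all dimensions, under weaker regularity assumptions than ours, that
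$$\mathbb P(Z>t)\sim c_0\,t^{-\kappa_0}\int_Ag_{\kappa_0},\qquad c_0=(1-\kappa_0^{-1})\,\overline C_{\gamma,d}>0,\tag{1.1}$$
where $\overline C_{\gamma,d}$ is his reflection coefficient. Later work treats the leading term for critical chaos [W2] and for boundary singularities [HL].

To my knowledge, continuation of the moments to all of $\mathbb C$ was known only through exact formulas in dimensions one and two. These include the circle [Re], the interval [RZ] and the DOZZ formula [KRV]. Chatterjee and Witten [CW] explain the nonperturbative poles of the DOZZ formula that lie on the boundary of the region where the moments converge. They point out that understanding the others requires continuing the path integral beyond that region.

A smooth density was obtained for exactly scale invariant kernels in [RoV]. The general case is mentioned as open in [W].

### 1.2. Results

Let $q(s)=\frac{\gamma^2}2s(s-1)-d(s-1)$. For $m=0,1,2,\dots$ let $\kappa_m$ be the larger root of $q(s)=m$:
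$$\kappa_m=\tfrac12\Big(\kappa_0+1+\sqrt{(\kappa_0-1)^2+4m\kappa_0/d}\Big).$$
Thus $1<\kappa_0<\kappa_1<\cdots$ and $\kappa_d=\kappa_0+1$.

Let $\Sigma$ be the set of nonempty finite sums of the numbers $1,\kappa_0,\kappa_1,\dots$, with repetitions allowed. Let $\Sigma_*\subset\Sigma$ consist of the sums containing at least one $\kappa_m$. Both sets are locally finite.

To count logarithms, put $\ell(\sigma)=0$ for $\sigma\in\Sigma\setminus(\Sigma+\Sigma)$. For $\sigma\in\Sigma+\Sigma$ define recursively
$$\ell_2(\sigma)=\max_{\sigma'+\sigma''=\sigma}\big(\ell(\sigma')+\ell(\sigma'')\big),\qquad \ell(\sigma)=\ell_2(\sigma)+\mathbf 1\{\sigma=\kappa_m\text{ for some }m\}.$$
In particular $\ell=0$ on $\Sigma\setminus\Sigma_*$.

**Theorem 1.**

(a) *The function $\mathbb EZ^s$ extends meromorphically to $\mathbb C$. Its poles lie in $\Sigma_*$, and the pole at $\sigma$ has order at most $\ell(\sigma)+1$. In each vertical strip it decays faster than any power of $|\operatorname{Im}s|$.*

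(b) *$Z$ has a $C^\infty$ density on $\mathbb R$. There are polynomials $P_\sigma$, of degree at most $\ell(\sigma)$, such that for every $N$,*
$$\mathbb P(Z>t)=\sum_{\sigma\in\Sigma_*,\ \sigma\le N}t^{-\sigma}P_\sigma(\log t)+O(t^{-N})\qquad(t\to\infty).$$
*The expansion can be differentiated any number of times.*

**Theorem 2.** *For $d\ge2$ there is $c_1=c_1(\gamma,d)>0$ such that, for every $\varepsilon>0$,*
$$\mathbb P(Z>t)=c_0\,t^{-\kappa_0}\int_Ag_{\kappa_0}\;-\;c_1\,t^{-\kappa_1}\int_{\partial A}g_{\kappa_1}\;+\;O(t^{-\kappa_2+\varepsilon}).$$

In our notation, [RV] allows $\delta<(\kappa_1-\kappa_0)/(\kappa_1+1)$. By Theorem 2, the exact range for smooth domains is $\delta<\kappa_1-\kappa_0$. For $d=2$ and $\gamma=1$, the first two exponents are $4$ and $(5+\sqrt{17})/2$.

The next theorem shows that sums of exponents do occur. Coercivity is a nondegeneracy condition defined in Section 2.

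**Theorem 3.** *Let $\gamma^2$ be transcendental and $K$ coercive. Let $A_1,\dots,A_n$ be domains as above with disjoint closures, and let $Z_1,\dots,Z_n$ be their masses. Let $\mathcal C=\{1,\kappa_0,\kappa_1\}$ if $d\ge2$ and $\mathcal C=\{1,\kappa_0\}$ if $d=1$. Suppose $\sigma$ is a sum of $n$ elements of $\mathcal C$. Then the coefficient of $\lambda^\sigma$ in the expansion of $\mathbb E\prod_i(1-e^{-\lambda Z_i})$ as $\lambda\downarrow0$ is*
$$\sum_{\substack{s_1,\dots,s_n\in\mathcal C\\ s_1+\dots+s_n=\sigma}}\int\prod_{i<j}e^{\gamma^2s_is_jK(x_i,x_j)}\prod_i m_{i,s_i}(dx_i)\;\ne\;0.\tag{1.2}$$
*Here $m_{i,1}=g\,dx$ and $m_{i,\kappa_0}=c_0\Gamma(1-\kappa_0)g_{\kappa_0}dx$ on $A_i$, and $m_{i,\kappa_1}$ is $-c_1\Gamma(1-\kappa_1)g_{\kappa_1}$ times surface measure on $\partial A_i$. If $\sigma\notin\mathbb N$, then $\sigma$ is a pole of $\mathbb EZ^s$ when $A$ is a suitable union of the $A_i$.*

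For $d=2$ and $f=0$, the terms without $\kappa_1$ have the Dotsenko–Fateev integrand with screening charges $\gamma$ and $\gamma\kappa_0=4/\gamma$. Their exponents $a+4b/\gamma^2$ form the lattice of screening poles in the DOZZ formula. Here that lattice arises in every dimension, without conformal symmetry.

Finally, let $Q=\frac\gamma2+\frac d\gamma$. Take finitely many distinct points $x_k\in A$ and real numbers $\alpha_k<Q$. Let $\Sigma_\alpha$ be the additive semigroup generated by $\Sigma$ and the positive roots of the equations
$$q_{\alpha_k}(s):=\tfrac{\gamma^2}2s^2-\gamma(Q-\alpha_k)s=m,\qquad m=0,1,2,\dots$$

**Theorem 4.** *Let $Z_\alpha=\int_Ag\prod_k|x-x_k|^{-\gamma\alpha_k}dM$. Then $\mathbb EZ_\alpha^s$ extends meromorphically to $\mathbb C$, with poles in $\Sigma_\alpha$. The same holds when $A=D$ is the sphere $\mathbb S^d$ and $|\cdot|$ is chordal distance.*

On $\mathbb S^2$, the Liouville correlation functions are explicit multiples of $\Gamma(-s)\mathbb EZ_\alpha^s$ at $s=(2Q-\sum\alpha_k)/\gamma$ [DKRV]. Theorem 4 continues this expression in $s$, with the $\alpha_k$ fixed.

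We do not claim that every allowed pole is present in every example, and we give no closed formula for $c_1$.

### 1.3. Method

We decompose the Laplace transform of $Z$ exactly over positions and scales, so that each local term requires mass in two separated regions. Up to a negligible error, the two regions can be made conditionally independent. Hence, if the Laplace transform is known to order $N$, the local terms are known to order $N+1$. Integrating over scales produces the denominators $m-q(s)$ and closes an induction.

Removing a self-similar part to gain integrability is the idea behind Goldie's implicit renewal theory [G]. Marking a point of the measure comes from [RV]. Kahane's interpolation formula was applied to tails in [W]. Section 5.2 is a finite-dimensional Malliavin argument; compare [AJJ] for imaginary chaos.

## 2. Preliminaries

We write $\mu(h)=\int h\,d\mu$, $B_r=B(0,r)$, and
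$$\mathcal D=\lambda\partial_\lambda,\qquad \widehat F(s)=\int_0^\infty F(\lambda)\lambda^{-s-1}d\lambda.$$

### 2.1. Standard facts

We use the following facts; see [K, RoV, BP], and [W, Section 2.3] for the last part of (G3).

- **(G1)** $M$ has no atoms and $\mathbb EM(dx)=dx$. For bounded, compactly supported $h$, the mollified approximations of $M(h)$ converge in $L^1$.
- **(G2)** Adding an independent smooth centred Gaussian field $Y$ to $X$ multiplies $M$ by $e^{\gamma Y-\frac{\gamma^2}2\mathbb EY^2}$.
- **(G3)** For a ball $B\Subset D$, $\mathbb EM(B)^s<\infty$ for all real $s<\kappa_0$. With the weight $|x-x_0|^{-\gamma\alpha}$, $\alpha<Q$, the moments are finite for $s<\min(\kappa_0,\frac2\gamma(Q-\alpha))$.
- **(G4)** Off the diagonals, $\mathbb EM^{\otimes n}(dx)\le\prod_{i<j}e^{\gamma^2K(x_i,x_j)}dx$. This follows from Fatou's lemma.
- **(G5)** Let $M_r$ be the chaos of a continuous Gaussian field on a compact set, with covariance $C_r$ smooth in $r$. Let $\Psi(m)=\int b\,dm^{\otimes n}\,e^{-m(h)}$, with $b,h$ bounded and $\operatorname{Re}h\ge0$. Gaussian integration by parts gives Kahane's formula
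$$\frac d{dr}\mathbb E\Psi(M_r)=\frac{\gamma^2}2\,\mathbb E\iint\partial_rC_r(y,y')\,\Psi''(M_r)(y,y')\,M_r(dy)M_r(dy'),$$
where $\Psi''$ is the second functional derivative.

Let $\|\cdot\|_*$ be the norm of $H^{-d/2}(\mathbb R^d)$, and put $\mathcal E_K(\varphi)=\iint K(x,y)\varphi(x)\varphi(y)\,dx\,dy$. A smooth truncation of $\log|x|$ has Fourier transform $O((1+|\xi|)^{-d})$. Hence $|\mathcal E_K(\varphi)|\le C\|\varphi\|_*^2$ for $\varphi$ supported in a fixed compact set. On such $\varphi$, a smooth kernel defines a compact form, with norm controlled by a $C^k$ norm of the kernel.

Call $K$ *coercive* if each compact subset of its domain admits $c>0$ with $\mathcal E_K(\varphi)\ge c\|\varphi\|_*^2$ for all $\varphi$ supported there. On any given ball there are $c,L_0>0$ such that
$$\mathcal E_{-\log|x-y|+L}(\varphi)\ge c\|\varphi\|_*^2\qquad\text{for all }L\ge L_0.\tag{2.1}$$
Indeed, if $\int\varphi=0$, the form is a positive multiple of $\int|\mathcal F\varphi(\xi)|^2|\xi|^{-d}d\xi$. In general, subtract $\int\varphi$ times a fixed bump function of integral one, and absorb the cross terms in $L(\int\varphi)^2$.

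### 2.2. Bounded families and expansions

A *bounded family* consists of an open set $U$, a compact set $V\subset U$, and a collection of pairs $(K,\Omega)$ with the following properties.

- The $K$ are uniformly coercive log-kernels on $U$, whose smooth parts form a bounded subset of $C^\infty(U\times U)$.
- The $\Omega\subset\mathbb R^d$ are open and uniformly smooth. This means that, in a ball of fixed radius about any boundary point and after a rigid motion, $\Omega=\{y_d>b(y_1,\dots,y_{d-1})\}$. Here $b(0)=0$, $\nabla b(0)=0$, and $b$ lies in a fixed bounded subset of $C^\infty$. We allow $\Omega=\mathbb R^d$.

Uniform smoothness is preserved by the maps $\Omega\mapsto(\Omega-x)/r$ with $r$ bounded above.

Let $p$ be a large even integer. The *data* are a pair $(K,\Omega)$ from the family, real smooth functions $w,v$ supported in $V$, and $z\in\mathbb C$ with $|z|=1$ and $\operatorname{Re}z>0$. Set
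$$\mu=\mathbf 1_\Omega w^pM,\qquad\nu=\mathbf 1_\Omega w^{p-1}vM,\qquad S(\lambda)=\mathbb E\big[\lambda\nu(1)e^{-z\lambda\mu(1)}\big].$$
Writing the weight as a high power will let us differentiate many times even where it vanishes.

We write $a\lesssim b$ if
$$|a|\le C\big(1+\|w\|_{C^k}+\|v\|_{C^k}+1/\operatorname{Re}z\big)^k\,b$$
for some $C,k$ that do not depend on the data, on $\lambda$, or on the position and scale variables introduced below.

A function $F$ of $\lambda$ and the data has an *expansion of order $N$ and type $\ell$* if
$$F(\lambda)=\sum_{\sigma\in\Sigma,\ \sigma<N}\ \sum_{j\le\ell(\sigma)}c_{\sigma,j}\lambda^\sigma\log^j\lambda+R(\lambda)\qquad(0<\lambda\le1),$$
where $c_{\sigma,j}\lesssim1$ and $\mathcal D^iR\lesssim\lambda^{N-\varepsilon}$ for every $i\ge0$ and $\varepsilon>0$. *Type $\ell_2$* is defined in the same way, using $\Sigma+\Sigma$ and $\ell_2$. The coefficients are uniquely determined by limits, so they inherit measurability from $F$.

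Since $\min\Sigma=1$, we have the following product rule.

**(P)** *If $F_1,F_2$ have expansions of order $N\ge1$ and type $\ell$, then $F_1F_2$ has an expansion of order $N+1$ and type $\ell_2$.*

The main step is the following proposition, proved in Section 4.

**Proposition 5.** *Given $N_*$, for all sufficiently large even $p$, the function $S$ has an expansion of order $N_*$ and type $\ell$ in every bounded family.*

## 3. Decoupling and cutting

**Lemma 6 (decoupling).** *Fix a bounded family and open sets $U_1,U_2\Subset U$ with disjoint closures. For each $K$ in the family, on $U_1\cup U_2$ we can write*
$$K=(K_1\oplus K_2)+\operatorname{Cov}(Y).$$
*Here the $K_i$ are uniformly coercive log-kernels on $U_i$, with smooth parts bounded in $C^\infty$. The field $Y$ is smooth, centred and Gaussian. Each exponential moment of each local $C^k$ norm of $Y$ is bounded uniformly in $K$.*

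*Proof.* We use canonical correlations. Let $\mathcal H_i\subset L^2(\mathbb P)$ be the closure of $\{X(\varphi):\varphi\in C_c^\infty(U_i)\}$. Let $\mathsf P:\mathcal H_2\to\mathcal H_1$ be the orthogonal projection. For a Gaussian variable $e$, let $\iota e$ denote the distribution $\varphi\mapsto\mathbb E[eX(\varphi)]$.

Choose $\psi\in C_c^\infty(U\setminus\bar U_2)$ equal to one on $U_1$. Since $K$ is smooth off the diagonal and coercive,
$$\|\psi\,\iota e\|_{H^k}\le C_k\|e\|\qquad(e\in\mathcal H_2,\ k\ge0).\tag{3.1}$$
Coercivity also gives a bounded map $H^{d/2}\to\mathcal H_1$ that sends $h$ to the vector representing the functional $X(\varphi)\mapsto\int h\varphi$. It sends $\psi\,\iota e$ to $\mathsf Pe$. So $\mathsf P$ factors through the embedding $H^k\to H^{d/2}$ of functions with fixed compact support, for every $k$. Its nonzero singular values $\varrho_1\ge\varrho_2\ge\cdots$ therefore satisfy $\varrho_j\le C_kj^{-k}$ for every $k$.

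Take orthonormal singular vectors $e_j\in\mathcal H_1$ and $e_j'\in\mathcal H_2$. Let $h_j$ equal $\iota e_j$ on $U_1$ and $\iota e_j'$ on $U_2$. Boundedness of $\mathcal E_K$ gives $\|h_j\|_{L^2}\le C$. On $U_1$ we have $\varrho_jh_j=\iota e_j'$, so (3.1) bounds each local Sobolev norm of $h_j$ by $C_k/\varrho_j$. The same holds on $U_2$ by symmetry. Interpolating with the $L^2$ bound, each local $C^k$ norm of $h_j$ is at most $C_k\varrho_j^{-1/4}$.

Put $Y=\sum_j\sqrt{\varrho_j}\,G_jh_j$, with independent standard normals $G_j$. Its local $C^k$ norms are at most $C_k\sum_j\varrho_j^{1/4}|G_j|$. This gives the exponential moments and the bounds on $\operatorname{Cov}(Y)$. By the singular value decomposition, $\operatorname{Cov}(Y)=K$ on $U_1\times U_2$.

Define $K_i=K-\operatorname{Cov}(Y)$ on $U_i\times U_i$. Bessel's inequality gives $\mathcal E_{K_i}\ge(1-\varrho_1)\mathcal E_K$. For $\varphi_i\in C_c^\infty(U_i)$,
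$$\|X(\varphi_1)\|\le C\|\psi(\varphi_1-\varphi_2)\|_*\le C'\|X(\varphi_1)-X(\varphi_2)\|.$$
Hence $2(1-\varrho_1)=\|e_1-e_1'\|^2\ge (C')^{-2}$, which proves uniform coercivity. ∎

**Lemma 7 (cutting).** *Let $R_1,\dots,R_n$ be disjoint compact sets. Let $0\le\zeta_j\le1$ be smooth functions with $\zeta_j=1$ off $R_j$, and put $\zeta_I=\prod_{j\in I}\zeta_j$. For every finite measure $m$,*
$$\Big|\mathcal D^i\sum_{I\subset\{1,\dots,n\}}(-1)^{|I|}e^{-z\lambda m(\zeta_I^p)}\Big|\le C_{i,n}(\operatorname{Re}z)^{-i}\,\lambda^n\prod_jm(R_j).$$

*Proof.* We have $m(\zeta_I^p)=m(1)-\sum_{j\in I}m(1-\zeta_j^p)$. So the left side is an $n$-fold difference of $(u\partial_u)^ie^{-zu}$, with increments at most $\lambda m(R_j)$. The $n$-th derivative of this function is bounded by $C_{i,n}(\operatorname{Re}z)^{-i}$ on $[0,\infty)$. ∎

We also need a consequence of Hölder's inequality. If $e_1,\dots,e_n\ge0$ and $e=\sum e_i\le p$, then for bounded real $\omega$,
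$$\prod_{i=1}^n\lambda m(|\omega|^{p-e_i})\;\big|e^{-z\lambda m(\omega^p)}\big|\le C_n(\operatorname{Re}z)^{-n}\big(\lambda m(1)\big)^{e/p}.\tag{3.2}$$
This follows from $m(|\omega|^{p-e_i})\le m(\omega^p)^{1-e_i/p}m(1)^{e_i/p}$.

## 4. Proof of Proposition 5

Fix an integer $J\ge2$ with $J>q(N_*+1)$, and let $p-3\ge4J(N_*+1)$. Since $\mathcal D^iS\lesssim\lambda$, the function $S$ has an expansion of order $1$.

Assume that, for some $1\le N\le N_*$, $S$ has an expansion of order $N$ and type $\ell$ in every bounded family. We prove the same with $N+\frac12$ in place of $N$.

### Step 1. A local functional that gains one order

Fix a radial function $\theta\in C_c^\infty(B_1)$ with $\theta\ge0$ and $\int\theta=1$. Fix a radial nonincreasing $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_2$. Put
$$k(y,y')=\theta(y)\,(y'-y)\cdot\nabla(\chi^p)(y')\le0,$$
$$H(\lambda)=\mathbb E\Big[\lambda^2\iint k(y,y')\,\nu(dy)\mu(dy')\;e^{-z\lambda\mu(\chi^p)}\Big].$$
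The two variables of $k$ are separated. So (G4) and (3.2) give
$$\mathcal D^iH\lesssim\min(\lambda^2,\lambda).\tag{4.1}$$

**Claim.** *In every bounded family, $H$ has an expansion of order $N+1$ and type $\ell_2$.*

Take $n\ge N$ disjoint closed spherical shells $R_j\subset\{1<|y|<2\}$. Choose $\zeta_j$ as in Lemma 7, vanishing on a thinner shell inside $R_j$. Let $H_I$ be $H$ with $\chi$ replaced by $\chi\zeta_I$ in the exponential. By Lemma 7 and (G4),
$$\mathcal D^i\sum_I(-1)^{|I|}H_I\lesssim\lambda^{n+2}.$$
Since $H_\emptyset=H$, it suffices to treat $H_I$ for $I\neq\emptyset$.

In that case $w\chi\zeta_I=w_1+w_2$, where $w_1$ is supported inside one of the thin shells and $w_2$ outside it. The kernel $k$ is a sum of $d+1$ products $a(y)\,b(y')\chi(y')^{p-1}$, with $a$ supported in $B_1$ and $b$ supported in $\{2\le|y'|\le3\}$. Put $v_1=av$ and $v_2=bw$. The corresponding term of $H_I$ is
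$$\mathbb E\prod_{i=1}^2\lambda M(\mathbf 1_\Omega w_i^{p-1}v_i)\,e^{-z\lambda M(\mathbf 1_\Omega w_i^p)}.$$

Apply Lemma 6 to fixed neighbourhoods of the parts of $V$ inside and outside the thin shell. Put $G=\exp\big((\gamma Y-\frac{\gamma^2}2\mathbb EY^2)/p\big)$. By (G2), the term equals
$$\mathbb E_Y\prod_{i=1}^2S(\lambda;K_i,\Omega,Gw_i,Gv_i,z).$$
Apply the induction hypothesis and (P). All bounds are polynomial in local $C^k$ norms of $G$, and these norms have uniformly bounded moments of every order. So we may average over $Y$, which proves the claim.

### Step 2. An exact decomposition over scales

For $r>0$ let
$$\Psi(r)=\lambda\int\nu(dx')\int du\,\theta(u)\exp\Big(-z\lambda\int\chi^p\Big(u+\frac{x''-x'}r\Big)\mu(dx'')\Big).$$
Fix $R>1+\operatorname{diam}V$. Then $\Psi(R)=\lambda\nu(1)e^{-z\lambda\mu(1)}$. Since $\mu$ has no atoms, $\Psi(0+)=\lambda\nu(1)$.

Let $\mu_{x,r},\nu_{x,r}$ be the images of $\mu,\nu$ under $x'\mapsto(x'-x)/r$. Differentiating $\Psi$ and then substituting $x=x'-ru$ gives
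$$\lambda\nu(1)\big(e^{-z\lambda\mu(1)}-1\big)=z\int_0^R\frac{dr}{r^{d+1}}\int dx\;\lambda^2\iint k\,d\nu_{x,r}\,d\mu_{x,r}\;e^{-z\lambda\mu_{x,r}(\chi^p)}.\tag{4.2}$$
Since $k\le0$, the same identity for $|\nu|$ and $\operatorname{Re}z$ bounds the absolute integral by $\lambda|\nu|(1)/\operatorname{Re}z$. We may therefore take expectations under the integrals.

Choose a small $r_0>0$, depending on the family. For $\operatorname{dist}(x,V)\le9r_0$ and $|r|\le r_0$, define on $B_6$
$$K_{x,r}(y,y')=-\log|y-y'|+\log(1/r_0)+f(x+ry,x+ry').$$
Its last term is $f(x,x)+O(r_0)$ in each $C^k$ norm. By (2.1), these kernels are uniformly coercive when $r_0$ is small.

For $0<r\le r_0$, let $H(\lambda;x,r)$ be $H$ for the kernel $K_{x,r}$, the domain $(\Omega-x)/r$, and the weights $w(x+r\,\cdot)$ and $v(x+r\,\cdot)$. Cutting off the weights outside $B_3$ does not affect $H$, so these data lie in one bounded family. The function vanishes when $\operatorname{dist}(x,V)>3r$. Put
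$$\overline H(\lambda,r)=\int H(\lambda;x,r)\,dx.$$

We have $K(x+ry,x+ry')=K_{x,r}(y,y')+\log(r_0/r)$. By (G2), the image of $M$ has on $B_6$ the law of $W_rM_{K_{x,r}}$, where $W_r$ is an independent lognormal variable with
$$r^{-d}\,\mathbb EW_r^s=r^{d(s-1)}(r_0/r)^{\frac{\gamma^2}2s(s-1)}=r_0^{d(s-1)}(r/r_0)^{-q(s)}.\tag{4.3}$$
So (4.2) yields
$$S_0(\lambda):=S(\lambda)-\lambda\,\mathbb E\nu(1)=z\int_0^{r_0}\mathbb E\,\overline H(\lambda W_r,r)\frac{dr}{r^{d+1}}+S_1(\lambda),\tag{4.4}$$
where $S_1$ is the contribution of $r_0\le r\le R$.

The pairs $(x,r)$ contributing to $S_1$ lie in a compact set. Their rescaled data, with kernel $K(x+r\,\cdot,x+r\,\cdot)$ and with the factor $r^d$ absorbed into the weights, lie in finitely many bounded families. By Step 1, both $S_1$ and $\overline H(\cdot,r)$ satisfy (4.1) and have expansions of order $N+1$ and type $\ell_2$, uniformly in $r$.

### Step 3. Smoothness in the scale

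We show that $\overline H$ extends to $r=0$ as a $C^{p-3}$ function of $r\in[0,r_0]$, with
$$\mathcal D^i\partial_r^j\overline H\lesssim1+\lambda\qquad(i\ge0,\ j\le p-3).\tag{4.5}$$

Let $H^\circ(\lambda;x,r)$ be defined like $H(\lambda;x,r)$, but with domain $\mathbb R^d$. It makes sense for $|r|\le r_0$. The difference $H-\mathbf 1_\Omega(x)H^\circ$ vanishes when $\operatorname{dist}(x,\partial\Omega)\ge3r$. Use normal coordinates $x=\xi+r\tau n(\xi)$, where $n$ is the inner normal. Then
$$\overline H(\lambda,r)=\int_\Omega H^\circ(\lambda;x,r)\,dx+r\int_{\partial\Omega}\int_{-3}^3\mathcal J(\xi,r\tau)\,\big[H-\mathbf 1_{\tau>0}H^\circ\big](\lambda;\xi+r\tau n,r)\,d\tau\,d\xi.\tag{4.6}$$
The Jacobian $\mathcal J(\xi,\cdot)$ is a polynomial with bounded coefficients, and $\mathcal J(\xi,0)=1$. So it suffices to prove (4.5) for each integrand. We treat $H(\lambda;\xi+r\tau n,r)$. The terms $H^\circ$ are handled identically, with $\Phi_r$ below equal to the identity and $B=B_4$.

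In the coordinates at $\xi$, put
$$\Phi_r(u)=u+r^{-1}b(ru_1,\dots,ru_{d-1})\,\mathbf e_d.$$
This map is smooth down to $r=0$, is uniformly bi-Lipschitz on $B_4$, and has Jacobian one. Within $B_3$, the rescaled domain is the image under $\Phi_r$ of the fixed set $B=B_4\cap\{u_d>-\tau\}$.

Mollify the field with covariance $K_{x,r}$ at scale $\eta$, and then pull it back by $\Phi_r$. Let $M_r$ be the resulting chaos on $B$. Its covariance is
$$C_r(u,u')=L_\eta\big(\Phi_r(u)-\Phi_r(u')\big)+\text{a uniformly smooth function}.$$
Here $L_\eta$ is a mollification of $-\log|\cdot|$, so $|\nabla^jL_\eta(y)|\le C_j|y|^{-j}$ for $j\ge1$. Every $r$-derivative of $\Phi_r(u)-\Phi_r(u')$ is $O(|u-u'|)$. It follows that $|\partial_r^jC_r|\le C_j$ for $j\ge1$, uniformly in $\eta$.

Let $\omega_r=(\chi\,w(x+r\,\cdot))\circ\Phi_r$. Consider terms of the form
$$\mathbb E\Big[\lambda^n\int_{B^n}b_r(u)\prod_{i=1}^n\omega_r(u_i)^{p-e_i}\,M_r^{\otimes n}(du)\;e^{-z\lambda M_r(\omega_r^p)}\Big],\tag{4.7}$$
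where $\partial_r^jb_r\lesssim1$ for all $j\ge0$. Call $e=\sum e_i$ the *defect*. The mollified $H$ has this form, with $n=2$ and $e=2$.

Differentiating (4.7) gives a finite sum of terms of the same form:

- Applying $\mathcal D$, or differentiating $b_r$, preserves the defect.
- Differentiating the covariance by (G5) preserves the defect.
- Differentiating $\omega_r$, in the product or in the exponential, raises the defect by one.

As long as $e\le p$, (3.2) bounds each term by $\lesssim\mathbb E(\lambda M_r(B))^{e/p}\lesssim1+\lambda$. So we control $p-2$ derivatives in $r$ and all powers of $\mathcal D$, uniformly in $\eta$.

As $\eta\to0$, the mollified $H$ converges by (G1), with uniform integrability supplied by (3.2). The Arzelà–Ascoli theorem now gives (4.5).

### Step 4. The Mellin transform

Let
$$\Pi(s)=\prod_{\sigma\in\Sigma+\Sigma,\ \sigma<N+1}(s-\sigma)^{\ell_2(\sigma)+1}.$$
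The operator $\Pi(\mathcal D)$ annihilates the terms in the expansion of $\overline H$. Hence $F=\mathcal D^i\Pi(\mathcal D)\overline H$ satisfies $F\lesssim\lambda^{N+1-\varepsilon}$ for $\lambda\le1$, uniformly in $r\in[0,r_0]$.

Apply the interpolation inequality
$$\|F\|_{C^j}\le C\,\|F\|_{C^0}^{1-j/(p-3)}\,\|F\|_{C^{p-3}}^{j/(p-3)}$$
in the variable $r$. By (4.5) and the choice of $p$,
$$\partial_r^j\mathcal D^i\Pi(\mathcal D)\overline H\lesssim\min(\lambda^{N+1/2},\lambda)\qquad(j\le J).\tag{4.8}$$

Let $h(s,r)$ be the Mellin transform of $\overline H(\cdot,r)$. By (4.1) it is defined for $1<\operatorname{Re}s<2$. By (4.8), $\Pi(s)h(s,r)$ extends holomorphically to the strip
$$\mathcal S=\{1<\operatorname{Re}s<N+\tfrac12\}.$$
The extension is $C^J$ in $r$. On closed substrips, it and its first $J$ derivatives in $r$ are $\lesssim(1+|s|)^{-i}$ for every $i$. The function $\Pi\widehat S_1$ is likewise holomorphic and rapidly decreasing in $\mathcal S$.

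For $1<\operatorname{Re}s<\min(2,\kappa_0)$ we have $q(\operatorname{Re}s)<0$. So (4.3), (4.4) and Fubini's theorem give
$$\widehat S_0(s)=z\,r_0^{d(s-1)}\int_0^1u^{-q(s)-1}h(s,r_0u)\,du+\widehat S_1(s).$$
Expand $\Pi h$ in $u$ by Taylor's formula, with remainder $O(u^J)$. Throughout $\mathcal S$ we have $\operatorname{Re}q(s)\le q(\operatorname{Re}s)<J$, so the integral of the remainder converges there. We obtain
$$\widehat S_0(s)=z\sum_{m<J}\frac{r_0^{d(s-1)+m}\,\partial_r^mh(s,0)}{m!\,(m-q(s))}+\frac{E(s)}{\Pi(s)},\tag{4.9}$$
where $E$ is holomorphic and rapidly decreasing in $\mathcal S$.

The only zero of $m-q(s)$ in $\operatorname{Re}s>1$ is the simple zero $\kappa_m$. Hence the poles of $\widehat S_0$ in $\mathcal S$ lie in $\Sigma$, and the pole at $\sigma$ has order at most $\ell(\sigma)+1$.

Finally, write $S_0(\lambda)=\frac1{2\pi i}\int\widehat S_0(s)\lambda^sds$ on a vertical line just to the right of $1$. Move the line to $\operatorname{Re}s=N+\frac12-\varepsilon$. The residues give the terms of an expansion of type $\ell$, with coefficients $\lesssim1$ by Cauchy's estimates. The new integral and all its $\mathcal D$-derivatives are $\lesssim\lambda^{N+1/2-\varepsilon}$. This completes the induction. ∎

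## 5. Proof of Theorem 1

### 5.1. Continuation for an arbitrary log-kernel

Let $T(\lambda)=\mathbb Ee^{-z\lambda\mu(1)}$. Taking $v=w$ gives $\mathcal DT=-zS$. So Proposition 5 gives an expansion of $T-1$ for coercive kernels. We now remove coercivity for a fixed log-kernel $K$ and a fixed $w\in C_c^\infty(D)$.

Take a compact set $V'\subset D$ whose interior contains $\operatorname{supp}w$. Consider $\mathcal E_K$ on the elements of $H^{-d/2}$ supported in $V'$. It is nonnegative, and by (2.1) it is the sum of a coercive form and a compact form. Its null space $\mathcal N$ is therefore finite-dimensional. By weak compactness, $\mathcal E_K$ is coercive on every closed subspace that meets $\mathcal N$ trivially.

A nonzero element of $H^{-d/2}$ has infinite support. Hence for any $n$ there are disjoint finite sets $F_1,\dots,F_n\subset D$, each of which meets the support of every nonzero element of $\mathcal N$. To construct $F_j$, add previously unused points one at a time. Choose each point to lower the dimension of the subspace of $\mathcal N$ vanishing near the points chosen so far.

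Apply Lemma 7 with disjoint neighbourhoods $R_j$ of the $F_j$, and with $\zeta_j=0$ near $F_j$. Writing $T_I$ for $T$ with weight $w\zeta_I$, we get from (G4)
$$T-1=-\sum_{I\ne\emptyset}(-1)^{|I|}(T_I-1)+R,\qquad\mathcal D^iR\lesssim\lambda^n.\tag{5.1}$$
If $j\in I$, then $w\zeta_I$ is compactly supported in $\operatorname{int}V'\setminus F_j$, where $K$ is coercive. Taking $n\ge N_*$, we conclude that $T-1$ has an expansion of order $N_*$ and type $\ell$.

Now take $\Omega=A$ and $w^p=g$ on $\bar A$. Then $T(\lambda)=\mathbb Ee^{-z\lambda Z}$ does not depend on $p$, so it has expansions of all orders. For $0<\operatorname{Re}s<1$,
$$\widehat{(T-1)}(s)=z^s\,\Gamma(-s)\,\mathbb EZ^s.\tag{5.2}$$
Integrating the expansion over $(0,1]$ continues the left side to $\operatorname{Re}s>0$. Its poles lie at points $\sigma\in\Sigma$ and have order at most $\ell(\sigma)+1$. A point of $\Sigma\setminus\Sigma_*$ is an integer with $\ell=0$, so the pole there is accounted for by $\Gamma(-s)$. Together with (G3), this proves the continuation and the statement about poles.

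Let $\tau=\operatorname{Im}s$. For $\frac12\le\operatorname{Re}s\le N$ and $|\tau|\ge1$, the left side of (5.2) is at most $C(\operatorname{Re}z)^{-k}$. Choose
$$\arg z=-\operatorname{sgn}(\tau)\Big(\frac\pi2-\frac1{|\tau|}\Big).$$
Then $|z^s|=e^{\pi|\tau|/2-1}$ and $\operatorname{Re}z=\sin(1/|\tau|)$. By Stirling's formula, and by (G3) for $\operatorname{Re}s\le\frac12$,
$$\mathbb EZ^s\text{ grows at most polynomially in every vertical strip.}\tag{5.3}$$

### 5.2. Decay on the imaginary axis

**Lemma 8.** *For every $k$, $\mathbb EZ^{i\tau}=O(|\tau|^{-k})$ as $|\tau|\to\infty$.*

*Proof.* Fix $n\ge2$. Let $\mu=\mathbf 1_AgM$, and for a measure $m$ on $\bar A$ put
$$\Delta(m)=\int\prod_{i<j\le n}|x_i-x_j|^{\gamma^2}\,m^{\otimes n}(dx).$$
By (G4), $\mathbb E\Delta(\mu)<\infty$.

Let $\mathcal V=\{K\varphi:\varphi\in C_c^\infty(D)\}$, a space of smooth functions. No nonzero finitely supported signed measure annihilates $\mathcal V$, because its potential is unbounded near its atoms. In particular, the restriction of $\mathcal V$ to $A$ is infinite-dimensional.

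The function $\Delta$ vanishes only on finitely supported measures. So the open sets $\{\Delta>0\}$ and $\{m:m(h)\ne0\}$, $h\in\mathcal V$, cover the compact space of probability measures on $\bar A$. We can therefore choose a finite tuple $h=(h_1,\dots,h_l)$ in $\mathcal V$ such that
$$\Delta(m)+|m(h)|\ge c>0\qquad\text{for all probability measures }m\text{ on }\bar A.\tag{5.4}$$

Enlarge the tuple, orthonormalise it and reorder it. We may then assume that $h_i=K\varphi_i$, that the $a_i=X(\varphi_i)$ are independent standard normals, and that $h_1,\dots,h_n$ are linearly independent on $A$. The field $X-a\cdot h$ is independent of $a$. By (G2), $\mu=e^{\gamma a\cdot h}\mu'$, where $\mu'$ is a chaos on $A$ with a smooth positive weight, independent of $a$.

*Small values of $\mu(h)$.* Choose balls $O_1,\dots,O_n\Subset A$ such that $|\det(h_i(x_j))_{i,j\le n}|$ is bounded below on $O_1\times\dots\times O_n$. Condition on $\mu'$ and on $a_{n+1},\dots,a_l$. The map $(a_i)_{i\le n}\mapsto(\mu(h_i))_{i\le n}$ is the gradient of the strictly convex function $Z/\gamma$, so it is injective. Its Jacobian is
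$$\gamma^n\det\big(\mu(h_ih_j)\big)=\frac{\gamma^n}{n!}\int\det\big(h_i(x_j)\big)^2\mu^{\otimes n}(dx)\ge ce^{-C|a|}\prod_j\mu'(O_j).$$
Change variables. The Gaussian density absorbs $e^{C|a|}$, and (G3) controls the negative moments of the $\mu'(O_j)$. This gives
$$\mathbb P(|\mu(h)|\le\delta)\le C\delta^n.\tag{5.5}$$

*Small values of the gradient.* Put $\Lambda(a)=\log Z$, so that $\nabla\Lambda=\gamma\mu(h)/Z$. Suppose $|\nabla\Lambda|\le\varepsilon$, with $\varepsilon$ small. If $Z\le\varepsilon^{-1/2}$, then $|\mu(h)|\le\varepsilon^{1/2}/\gamma$. Otherwise (5.4), applied to $\mu/Z$, gives $\Delta(\mu)\ge\frac c2\varepsilon^{-n/2}$. By (5.5) and Markov's inequality,
$$\mathbb P(|\nabla\Lambda|\le\varepsilon)\le C\varepsilon^{n/2}.$$

*Integration by parts.* Every derivative of $\Lambda$ of positive order is a cumulant of the bounded functions $\gamma h_i$ under $\mu/Z$. It is therefore bounded by a deterministic constant.

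Insert a smooth cutoff in $\nabla\Lambda/\varepsilon$. On the part where $|\nabla\Lambda|\ge\varepsilon/2$, integrate by parts $j$ times in $a$ against the Gaussian density, using
$$e^{i\tau\Lambda}=\frac{\nabla\Lambda\cdot\nabla e^{i\tau\Lambda}}{i\tau|\nabla\Lambda|^2}.$$
Each integration by parts yields a factor $O((|\tau|\varepsilon^2)^{-1})$. Hence
$$|\mathbb EZ^{i\tau}|\le C\varepsilon^{n/2}+C_j(|\tau|\varepsilon^2)^{-j}.$$
Take $\varepsilon=|\tau|^{-1/4}$, $n\ge8k$ and $j\ge2k$. ∎

### 5.3. Conclusion

Consider a vertical strip with one side on the imaginary axis, and multiply $\mathbb EZ^s$ by a polynomial that removes its poles there. By (5.3), Lemma 8 and the Phragmén–Lindelöf convexity theorem, the product decays faster than every power, uniformly away from the other side. The strip is arbitrary, so (a) follows.

By Fourier inversion for $\log Z$, the variable $Z$ has the smooth density
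$$\frac1{2\pi i}\int_{i\mathbb R}\mathbb EZ^s\;t^{-s-1}ds\qquad(t>0).$$
Moving the contour to the left shows that the density and all its derivatives tend to zero as $t\downarrow0$. Moving it to the right gives the expansion of the density and all its derivatives as $t\to\infty$. Integrating from $t$ to $\infty$ gives (b). ∎

## 6. Proof of Theorem 2

### 6.1. The first two residues

First let $K$ be coercive. Take $z=1$ and $v=w$, and write $g=w^p$ and $Z=\mu(1)$. Here $g$ may vanish. Then $\widehat S_0(s)=\Gamma(1-s)\mathbb EZ^s$.

Use (4.9) with a fixed $N\ge\kappa_0+1$ and a fixed admissible $p$. In the strip $1<\operatorname{Re}s<\kappa_0+1$, the zeros of $\Pi$ are simple and lie at integers. So $1/(\Pi(s)\Gamma(1-s))$ is holomorphic there. For $m<d$, the pole of $\mathbb EZ^s$ at $\kappa_m$ is therefore at most simple, with residue
$$-\frac{r_0^{d(s-1)+m}\,\partial_r^mh(s,0)}{m!\,q'(s)\,\Gamma(1-s)}\bigg|_{s=\kappa_m}.\tag{6.1}$$

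The substitution $y\mapsto-y$ shows that $H^\circ(\lambda;x,r)$ is even in $r$. So in (4.6), the first integral alone gives $\overline H(\lambda,0)$, and the second alone gives $\partial_r\overline H(\lambda,0)$.

At $r=0$ the weight is the constant $g(x)$. The kernel is $-\log|y-y'|+\log(1/r_0)+f(x,x)$, and the domain is $\mathbb R^d$ or a half-space. A constant weight $g(x)$ multiplies the Mellin transform by $g(x)^s$. By (G2), adding a constant $L$ to the kernel multiplies it by $e^{\frac{\gamma^2}2s(s-1)L}$. Using rotation invariance, we obtain
$$r_0^{d(s-1)}h(s,0)=r_0^{-q(s)}\,a_0(s)\int_\Omega g_s,\qquad r_0^{d(s-1)+1}\partial_rh(s,0)=r_0^{1-q(s)}\,a_1(s)\int_{\partial\Omega}g_s.$$
The functions $a_0,a_1$ depend only on $d,\gamma,p,\theta,\chi$.

Take one example with $f$ constant and $g=1$ on a ball $\Omega$. It shows that $a_i(s)/\Gamma(1-s)$ is holomorphic in the strip, so the two identities hold throughout the strip. The powers of $r_0$ equal one at $\kappa_0$ and $\kappa_1$ respectively. Thus (6.1) gives
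$$\operatorname*{Res}_{s=\kappa_0}\mathbb EZ^s=-\kappa_0c_0\int_\Omega g_{\kappa_0},\qquad\operatorname*{Res}_{s=\kappa_1}\mathbb EZ^s=\kappa_1c_1\int_{\partial\Omega}g_{\kappa_1},\tag{6.2}$$
with constants depending only on $\gamma$ and $d$. The first formula holds for $d\ge1$ and the second for $d\ge2$.

These formulas extend to every log-kernel by (5.1). Indeed, for $n\ge2$ the disjointness of the $R_j$ gives $\sum_I(-1)^{|I|}\zeta_I^{ps}=\prod_j(1-\zeta_j^{ps})=0$.

The next element of $\Sigma_*$ after $\kappa_1$ is $\kappa_2\le\kappa_0+1$. So Theorem 1 gives the stated expansion, and (1.1) identifies $c_0$.

### 6.2. Positivity of $c_1$

Take $K=-\log|x-y|+L_0$ on $B_6$ and $g=1$. Let $Z_1=M(B_1)$ and $Z_2=M(B_2\setminus\bar B_1)$. For $1<\operatorname{Re}s<\kappa_0$,
$$F(s):=\mathbb E\big[(Z_1+Z_2)^s-Z_1^s-Z_2^s\big]=s(s-1)\,\mathbb E\int_0^{Z_1}\!\!\int_0^{Z_2}(a+b)^{s-2}\,db\,da.$$
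Thus $F(s)/(s(s-1))$ is the Mellin transform of a positive measure. By Landau's theorem, its right abscissa of convergence $s_*$, if finite, is a singularity.

By (6.2), the poles at $\kappa_0$ cancel in $F$. Hence $s_*\ge\kappa_1$. The residue of $F$ at $\kappa_1$ is $-2\kappa_1c_1\int_{\partial B_1}g_{\kappa_1}$.

For small $r$, place at least $cr^{1-d}$ points $\xi_i$ on $\partial B_1$, at mutual distances at least $10r$. Let $O_i^\pm=B((1\pm2r)\xi_i,r)$. For real $s>1$,
$$(Z_1+Z_2)^s-Z_1^s-Z_2^s\ge(2^s-2)\min(Z_1,Z_2)^s\ge(2^s-2)\sum_i\min\big(M(O_i^-),M(O_i^+)\big)^s.$$
By exact scaling, each summand has expectation $c_sr^{d-q(s)}$, with $c_s\in(0,\infty]$ independent of $r$ and $i$. So the left side has expectation at least $c\,r^{1-q(s)}$. This tends to infinity as $r\to0$ when $s>\kappa_1$.

Therefore $s_*=\kappa_1$, and $\kappa_1$ is a genuine simple pole of $F$. Since $F>0$ on $(1,\kappa_1)$, the residue is negative. Hence $c_1>0$. ∎

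## 7. Proof of Theorem 3

For $m\ne0,d$, the polynomials $(x-1)^2+4mx/d$ are squarefree and pairwise coprime. Their square roots, together with $1$, are therefore linearly independent over $\mathbb Q(x)$. Since $\kappa_0$ is transcendental, the numbers $1$ and $\kappa_m$, $m\ne d$, are linearly independent over $\mathbb Q$. As $\kappa_d=\kappa_0+1$, they generate $\Sigma$ freely.

It follows that all representations of $\sigma$ as a sum of $n$ elements of $\Sigma$ are permutations of the given one. It also follows that $\ell=0$ on $\mathcal C$.

Apply Lemma 6 repeatedly to neighbourhoods of the $\bar A_i$. This gives a smooth Gaussian field $Y$ conditionally on which the $Z_i$ are independent. Each $Z_i$ is then a chaos mass with weight $ge^{\gamma Y-\frac{\gamma^2}2\mathbb EY^2}$, for a coercive kernel with smooth part $f-\operatorname{Cov}(Y)$. The conditional version of $g_s$ is therefore
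$$g_s\,e^{s\gamma Y-\frac{s^2\gamma^2}2\mathbb EY^2}.$$

By (5.2) and (6.2), for $s\in\mathcal C$ the coefficient of $\lambda^s$ in $\mathbb E[1-e^{-\lambda Z_i}\mid Y]$ is
$$\int e^{s\gamma Y-\frac{s^2\gamma^2}2\mathbb EY^2}\,dm_{i,s}.$$
Multiply the conditional expansions and average over $Y$, as the bounds in Proposition 5 permit. Between different $A_i$ the covariance of $Y$ is $K$, so we obtain (1.2). Its terms are nonzero and all have the same sign.

Finally, $\prod_i(1-e^{-\lambda Z_i})=\sum_I(-1)^{|I|}e^{-\lambda\sum_{i\in I}Z_i}$. So the Laplace transform of the mass of some union contains the term $\lambda^\sigma$. If $\sigma\notin\mathbb N$, then (5.2) shows that the moments of that mass have a pole at $\sigma$. ∎

## 8. Proof of Theorem 4

In this section $z=1$. Expansions have exponents in the locally finite set $\Sigma_\alpha$, with finitely many logarithms at each exponent. Let
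$$T(\lambda)=\mathbb Ee^{-\lambda\mu(1)},\qquad\mu=\mathbf 1_\Omega w^p\prod_k|x-x_k|^{-\gamma\alpha_k}M.$$
We consider bounded families in which each $x_k$ lies in $V$ and every $\Omega$ contains a fixed ball around each $x_k$. We claim that, given $N_*$, the function $T-1$ has an expansion of order $N_*$ for all large even $p$. Without insertions this follows from Proposition 5.

**One insertion.** Place it at $0$, with weight $\alpha$. Trivially $T-1$ has an expansion of order $0$. Suppose it has one of order $N$ in all such families. We follow the four steps of Section 4.

*Step 1.* Define
$$H^*(\lambda)=\mathbb E\big[\lambda\,\mu\big(y\cdot\nabla(\chi^p)\big)\,e^{-\lambda\mu(\chi^p)}\big].$$
Cut along the same shells and decouple. The inner factor is now of the form $T$, which is known to order $N$. The outer factor is of the form $S$, because $|y|^{-\gamma\alpha/p}$ is smooth there and can be absorbed into the weights. It is $\lesssim\lambda$, and it is known to order $N+1$ by Proposition 5. Hence $H^*$ has an expansion of order $N+1$.

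*Step 2.* Differentiate $\exp(-\lambda\mu(\chi^p(\cdot/r)))$ in $r$ and integrate over $(0,R)$. This gives
$$T(\lambda)-1=\int_0^{r_0}\mathbb E\,H^*(\lambda r^{-\gamma\alpha}W_r,r)\,\frac{dr}r+T_1(\lambda).$$
Here $H^*(\cdot,r)$ is formed with the kernel $K_{0,r}$, the weight $w(r\,\cdot)$ and the domain $\mathbb R^d$. The large-scale part $T_1$ has an expansion of order $N+1$, as before. The integrand has constant sign, so Fubini's theorem applies. By (4.3), $\mathbb E(r^{-\gamma\alpha}W_r)^s$ equals $r_0^{(d-\gamma\alpha)s}(r/r_0)^{-q_\alpha(s)}$.

*Step 3.* Fix $0<\delta<\min(\frac12,\frac2\gamma(Q-\alpha))$. Remove a small ball around $0$, mollify, and differentiate as in (4.7). This time apply (3.2) to the measure $|y|^{-\gamma\alpha}M_r$. The initial defect is one. While the defect is at most $\delta p$, only the $\delta$-th moment of the total mass of this measure is needed.

The covariances for different $r$ differ by a bounded amount. By Kahane's convexity inequality [K], these moments are therefore comparable to the one at $r=0$. Remove the mollification first and the small ball second, using (G3). We obtain
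$$\mathcal D^i\partial_r^jH^*\lesssim1+\lambda^\delta\qquad(j\le\delta p-2).$$
The same bound with $j=0$ applies to $T_1$.

*Step 4.* Fix an integer $J\ge1$ with $J>q_\alpha(N_*+1)$, and take $p$ with $\delta p-3\ge4J(N_*+1)$. Start from the strip $\delta<\operatorname{Re}s<\min(\frac12,\frac2\gamma(Q-\alpha))$, where $q_\alpha(\operatorname{Re}s)<0$. The same interpolation and Taylor expansion give (4.9) for $\widehat{(T-1)}$ on $\delta<\operatorname{Re}s<N+\frac12$, with denominators $m-q_\alpha(s)$. The new poles lie in $\Sigma_\alpha$. So $T-1$ has an expansion of order $N+\frac12$, which closes the induction.

**Several insertions.** Apply Lemma 7 with $n\ge N_*$ small shells around $x_1$. Up to $O(\lambda^n)$, $T$ is a linear combination of terms whose weight vanishes on a shell separating $x_1$ from the other insertions. By Lemma 6, each such term is the average of a product of two functions $T$, each with fewer insertions. The claim follows by induction on the number of insertions.

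**Arbitrary kernels.** The reduction (5.1) applies unchanged, with the sets $R_j$ chosen to avoid the $x_k$.

**The sphere.** Apply Lemma 7 with $n\ge N_*$ disjoint caps avoiding the $x_k$, and with $\zeta_j=0$ near the centre of the $j$-th cap. In a term with $j\in I$, project stereographically from that centre. The weight becomes compactly supported in $\mathbb R^d$, and chordal distance becomes
$$\frac{2|x-y|}{\sqrt{(1+|x|^2)(1+|y|^2)}}.$$
So the kernel becomes a log-kernel on $\mathbb R^d$, and the remaining smooth positive factors can be absorbed into $w$. Each term is then of the kind already treated.

In all cases $\mathbb Ee^{-\lambda Z_\alpha}-1$ has expansions of every order, with exponents in $\Sigma_\alpha$. By (G3), $\mathbb EZ_\alpha^s$ is holomorphic on a half-plane containing $\{\operatorname{Re}s\le0\}$, and (5.2) holds for small positive $\operatorname{Re}s$. Integrating the expansion over $(0,1]$ gives the continuation to $\mathbb C$, with poles in $\Sigma_\alpha$. ∎
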